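\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bB}{{\mathbb B}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\frakh}{{\mathfrak h}}
\newcommand{\frakk}{{\mathfrak k}}
\newcommand{\frakm}{{\mathfrak m}}
\newcommand{\rH}{{\mathrm H}}
\newcommand{\Cp}{{\bC_p}}
\newcommand{\hO}{{\widehat{\calO}}}
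\newcommand{\tD}{{\widetilde D}}
\newcommand{\tY}{{\widetilde Y}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\Hol}{{\mathrm{Hol}}}
\newcommand{\Pic}{{\mathrm{Pic}}}
\newcommand{\pr}{{\mathrm{pr}}}
\newcommand{\reg}{{\mathrm{reg}}}
\newcommand{\vol}{{\mathrm{vol}}}
\newcommand{\proet}{\mathrm{pro\acute{e}t}}

\begin{document}
\title[Perfectoid curves on projective varieties]{A nonlinear Deninger--Werner correspondence and perfectoid curves on projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use $p$-adic non-abelian Hodge theory to read off the Kodaira dimension of a projective variety over $\Cp$ from the perfectoid curves on it. A variety which is uniruled or has a good minimal model is swept out by the universal cover of a fixed curve if and only if it is not of general type. On a good minimal model, the free perfectoid curves recover the Iitaka fibration. To prove this, we extend the correspondence between representations and pro-finite-\'etale vector bundles to nonlinear actions on polydiscs. Then we construct curves on Calabi--Yau varieties to which the extended correspondence applies.
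\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Sec 1}
The canonical bundle of a complex projective manifold $X$ is reflected in the curves which move on $X$. By \cite{BDPP}, rational curves sweep out $X$ exactly when $K_X$ is not pseudo-effective. The failure of bigness is harder to see. Kobayashi proposed to detect it by transcendental maps, through the degeneration of an intrinsic measure (cf. \cite{Kob}). It is natural to look for a class of curves which does this over a $p$-adic field. We shall find such a class by means of the $p$-adic Simpson correspondence.

That theory began with the parallel transport of Deninger--Werner \cite{DW} and the generalised representations of Faltings \cite{Fal}. The correspondence for small objects was developed by Abbes--Gros--Tsuji \cite{AGT} and, in the framework of Liu--Zhu \cite{LZ}, by Wang \cite{Wan}. Heuer \cite{Heu25} removed the smallness condition on smooth proper rigid spaces; see \cite{Bha} for later developments. A generalised representation comes from a true representation exactly when it is trivial on the universal pro-finite-\'etale cover \cite{Heu22}. For a curve $D$ of positive genus this cover $\tD$ is a perfectoid space \cite{BGH}, and Xu--Zhu \cite{XZ} recently constructed period maps from it to $\bP^1$ when the genus is at least two. These correspondences concern linear objects.

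In this paper, we prove a nonlinear correspondence and use it to deform maps from $\tD$ to a projective variety. We call $\tD$ a {\bf perfectoid curve}. Consider a morphism $\Phi:\tD\times\bB^n\to X$, where $\bB^n$ is a polydisc, and write $\Phi_y=\Phi(y,-)$. We say that $\Phi$ {\bf sweeps out} $X$ if the $\Phi_y$ are not all equal and one of them is smooth somewhere. We say that it {\bf bends} if moreover, to first order, one can move one point of the curve while fixing such a point $y$. A non-constant member of the family is {\bf free} if all $\Phi_y$ are smooth at the corresponding parameter (Definition \ref{Dfn-family}). These notions imitate those for rational curves; in particular, the source does not vary in the family. Our main result is the following.

\begin{thm}[Theorem \ref{main}]\label{intro main}
Let $X$ be a smooth projective variety over $\Cp$ of dimension $d\geq 1$.
\begin{enumerate}
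\item If $X$ is of general type, then it is not swept out by perfectoid curves.
\item If $X$ is not of general type and has a good minimal model, then it is swept out by perfectoid curves.
\item If $X$ is uniruled, then it is swept out by a family which bends. If $\kappa(X)\geq 0$, then no family bends.
\item Let $X_0$ be a terminal projective variety with semiample canonical divisor, and let $\varphi$ be its Iitaka fibration. Every free perfectoid curve in $X_0^{\reg}$ lies in a fibre of $\varphi$. If $\varphi$ is not birational, then for every $k$, any $k$ general points of a general fibre lie on a free perfectoid curve.
\item If $K_X\equiv 0$, then every finite subset of $X(\Cp)$ lies on a non-constant curve $f:D\to X$ whose graph has an open neighbourhood in $D\times X$ of the form
\[
(\tD\times\bB^d)/\pi_1(D)
\]
for a continuous action of $\pi_1(D)$ on $\bB^d$.
\end{enumerate}
\end{thm}

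The minimal model and abundance conjectures predict that every non-uniruled variety has a good minimal model. We do not remove this hypothesis from (2). It holds in dimension at most three (cf. \cite{KM}), so we get the following.

\begin{cor}
A smooth projective variety over $\Cp$ of dimension $1$, $2$ or $3$ is of general type if and only if it is not swept out by perfectoid curves.
\end{cor}

Item (5) applies in every dimension to all Calabi--Yau and irreducible symplectic varieties. It persists under small deformations, which need not be algebraic (Corollary \ref{deformation}). For instance, every rigid analytic K3 surface close enough to a projective one in a smooth family is swept out by perfectoid curves, even if it contains no proper rigid curve. For abeloid varieties a phenomenon of this kind was found by Heuer \cite{Heu21}, who used the group structure.

If $K_X\equiv0$ and $D$ has genus $g\geq 2$, then the space of maps $D\to X$ has negative expected dimension $d(1-g)$. The point is that the obstructions can disappear on $\tD$, with estimates strong enough for convergence. This is the content of our second result.

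\begin{thm}[Theorem \ref{nonlinear} and Corollary \ref{suspension}]\label{intro nonlinear}
Let $Y$ be a connected smooth proper rigid space over $\Cp$. Then germs of continuous actions of $\pi_1(Y)$ on a pointed polydisc are equivalent to nonlinear generalised representations on $Y$ whose linear part comes from a representation. In particular, if a smooth morphism $Z\to Y$ has a section whose normal bundle comes from a representation, then a neighbourhood of the section is the suspension of such an action.
\end{thm}

Over $\bC$, a compact group of germs is linearisable, and the analogous problem meets both cohomological obstructions and small divisors (cf. \cite{Ued}). A nonlinear correspondence of a different nature, in characteristic $p$, has been studied by Sheng \cite{She}.

To apply Theorem \ref{intro nonlinear}, we need curves on which $T_X$ comes from a representation. If $K_X\equiv 0$, then $T_X$ is semistable of degree zero on a general complete intersection curve of large degree. Whether this is enough is a case of Faltings' question (cf. \cite[Question 1.1.4]{XZ}), which we do not address. Instead, we construct curves on which $T_X$ is a successive extension of line bundles of degree zero (Theorem \ref{solvable curves}). The construction combines a Bochner argument on a flag bundle with the differentiability of the volume \cite{BFJ}. It is inspired by the duality theorem of \cite{BDPP} and by the results of Nakayama \cite{Nak} and H\"oring--Peternell \cite{HP} on the failure of pseudo-effectivity for cotangent bundles.

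\subsection{Notations}
We denote by $\calO_{\Cp}$ the ring of integers of $\Cp$ and by $\frakm$ its maximal ideal. Rigid spaces are separated and are regarded as adic spaces over $\Cp$. Varieties are irreducible, and we use the same letter for a variety and its analytification. A {\bf curve} $D$ is smooth, projective and connected. We write $\bB^n(r)$ for the closed polydisc of radius $r\in|\Cp^{\times}|$ with coordinates $x=(x_1,\dots,x_n)$, and $\bB^n=\bB^n(1)$.

For a connected smooth proper rigid space $Y$ with a base point, $\tY$ is the limit of its pointed connected finite \'etale covers. It is a $\pi_1(Y)$-torsor in $Y_{\proet}$, and we also view it as a diamond. Let $\hO^+$ and $\hO$ be the completed structure sheaves of \cite{Sch}. For a quasi-compact quasi-separated (qcqs) object $V$ of $Y_{\proet}$ and $a\in\hO(V)$, put
\[
\|a\|=\inf\{|c| : c\in\Cp^\times,\ a\in c\,\hO^+(V)\}.
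\]
A vector bundle $E$ on $Y$ is {\bf trivial on $\tY$} if $E\otimes\hO$ is free there. This is what we mean by saying that $E$ comes from a representation.

A {\bf good minimal model} of $X$ is a terminal projective variety $X_0$ with $K_{X_0}$ semiample, together with a birational map $X\dashrightarrow X_0$ whose inverse contracts no divisor.

\subsection{Organization}
Section \ref{Sec 2} establishes the nonlinear correspondence. In Section \ref{Sec 3}, we work over the complex numbers and construct the required curves. Section \ref{Sec 4} contains the basic properties of families of perfectoid curves, and the main theorem is proved in Section \ref{Sec 5}. A lemma on pseudo-effective cones is postponed to the appendix.

\section{A nonlinear Deninger--Werner correspondence}\label{Sec 2}
In this section, $Y$ is a connected smooth proper rigid space over $\Cp$ and $\pi=\pi_1(Y)$.

\subsection{The universal cover}
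The two lemmas of this subsection are known (cf. \cite{Heu22} and \cite{DW}). We recall the proofs, as we need the precise estimate.

\begin{lem}\label{vanishing}
We have $\hO(\tY)=\Cp$, and $\rH^1(\tY,\hO^+)$ is killed by $\frakm$. Consequently, let $\{V_a\}$ be a finite covering of $\tY$ by qcqs objects, let $t>0$ and let $\eta>1$. Then every \v{C}ech $1$-cocycle of $\hO$ of norm $\leq t$ is the coboundary of a cochain of norm $\leq\eta t$.
\end{lem}
\begin{proof}
Write $\tY=\varprojlim Y_j$. By the primitive comparison theorem \cite[Theorem 5.1]{Sch}, $\rH^i(\tY,\calO^+/p)$ is almost isomorphic to $\varinjlim_j\rH^i(Y_j,\bF_p)\otimes\calO_{\Cp}/p$. This is $\calO_{\Cp}/p$ for $i=0$ and is zero for $i=1$. By induction on $n$, the map $\calO_{\Cp}/p^n\to\rH^0(\tY,\calO^+/p^n)$ is an almost isomorphism and $\rH^1(\tY,\calO^+/p^n)$ is almost zero. We pass to the limit by \cite[Lemmas 3.18 and 4.10]{Sch}. The last assertion follows because the first \v{C}ech cohomology group injects into $\rH^1$.
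\end{proof}

\begin{dfn}
A vector bundle on a curve is called {\bf solvable} if it has a filtration by subbundles whose graded pieces are line bundles of degree zero.
\end{dfn}

\begin{lem}\label{solvable is trivial}
Let $D$ be a curve of positive genus over $\Cp$. Every solvable bundle on $D$ is trivial on $\tD$.
\end{lem}
\begin{proof}
Since $\rH^1(\tD,\hO)=0$, it suffices to treat a line bundle $L$ of degree zero. Embed $D$ into its Jacobian $J$ and write $L=M|_D$ with $M\in\Pic^0(J)(\Cp)$. Trivialise the Poincar\'e bundle locally near $J\times\{0\}$, compatibly with its trivialisation on $J\times\{0\}$. This gives an open subgroup $U\subset\Pic^0(J)(\Cp)$ whose elements have transition functions in $1+p^2\calO^+$ on a finite affinoid covering of $J$. The quotient of the group of $\Cp$-points of an abelian variety by an open subgroup is torsion \cite[Theorem 4.1]{Col}. So $[N]^*M\cong M^{\otimes N}$ lies in $U$ for some $N\geq 1$.

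Thus $L$ has transition functions in $1+p^2\calO^+$ on a finite \'etale cover of $D$. By Lemma \ref{vanishing}, on $\tD$ their logarithms form the coboundary of a cochain of norm $\leq|p|^{3/2}$. The exponential of this cochain trivialises $L$.
\end{proof}

\subsection{Nonlinear generalised representations}
Fix $n\geq1$. For a qcqs object $V$ of $Y_{\proet}$, let $\calG_n(V)$ be the set of power series
\[
g(x)=\sum_{|I|\geq 1}c_Ix^I,\qquad c_I\in\hO(V)^n,
\]
with invertible linear part and with $\|c_I\|\leq M^{|I|}$ for some $M$. For $m\geq 2$ and $s\in|\Cp^{\times}|$, put
\[
G_m(s)(V)=\Big\{x+\sum_{|I|\geq m}c_Ix^I\ :\ \|c_I\|\leq s^{|I|-1}\Big\}.
\]
If $|\lambda|=s^{-1}$, then $g\mapsto\lambda^{-1}g(\lambda x)$ identifies $G_m(s)(V)$ with the set of series which are congruent to $x$ modulo degree $m$ and have coefficients in the unit ball of $\hO(V)$. So $G_m(s)(V)$ is a group under composition. Taking the part of degree $m$ is a homomorphism to an additive group, with kernel $G_{m+1}(s)(V)$.

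Every element of $\calG_n(V)$ is the composite of a linear map and an element of some $G_2(s)(V)$. It follows that $\calG_n$ is a sheaf of groups. It also follows that each $g\in\calG_n(V)$ defines an open immersion $V\times\bB^n(r)\to V\times\mathbb A^n$ for small $r$, because $G_2(s)(V)$ acts on $V\times\bB^n(r)$ when $rs<1$. We define the group $\calG_n(\Cp)$ in the same way.

\begin{dfn}
\begin{enumerate}
\item A {\bf nonlinear generalised representation} of rank $n$ on $Y$ is a $\calG_n$-torsor on $Y_{\proet}$. Its {\bf linear part} is the locally free $\hO$-module induced by $\calG_n\to\GL_n(\hO)$.
\item A {\bf nonlinear representation} of rank $n$ is a homomorphism $\rho:\pi\to\calG_n(\Cp)$ whose coefficients $c_I(\gamma)$ are continuous in $\gamma$ and satisfy $|c_I(\gamma)|\leq M^{|I|}$ with $M$ independent of $\gamma$. Isomorphisms are given by conjugation in $\calG_n(\Cp)$.
\end{enumerate}
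\end{dfn}

\begin{rmk}\label{action on disc}
The linear part of $\rho$ has compact image, so after a linear change of coordinates it lies in $\GL_n(\calO_{\Cp})$. Then $\rho$ is a continuous action of $\pi$ on $\bB^n(r)$ for all small $r$. Thus nonlinear representations are the germs of continuous actions on a pointed polydisc.
\end{rmk}

\begin{thm}\label{nonlinear}
Descent along $\tY\to Y$ gives an equivalence from the groupoid of nonlinear representations of $\pi$ to the groupoid of nonlinear generalised representations on $Y$ whose linear part is trivial on $\tY$.
\end{thm}
\begin{proof}
By Lemma \ref{vanishing} and \cite[Lemma 3.16]{Sch}, $\hO(\tY\times\pi^k)$ is the ring of continuous functions $\pi^k\to\Cp$ with the supremum norm. Hence the descent data on the trivial $\calG_n$-torsor over $\tY$ are the nonlinear representations, and isomorphisms between them are the conjugations by $\calG_n(\tY)=\calG_n(\Cp)$. It remains to show that a $\calG_n$-torsor on $\tY$ with trivial linear part is trivial.

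Represent the torsor by a cocycle $(g_{ab})$ on a finite covering $\{V_a\}$ by qcqs objects. After a linear change of the local trivialisations, all $g_{ab}$ have linear part $x$. So they lie in $G_2(s_2)$ for some $s_2$. Choose
\[
s_2<s_3<\cdots<s_{\infty}\quad\text{in }|\Cp^{\times}|,
\]
and put $g^{(2)}_{ab}=g_{ab}$. Suppose that we have a cocycle $(g^{(m)}_{ab})$ with values in $G_m(s_m)$. Its part of degree $m$ is an additive cocycle of norm $\leq s_m^{m-1}$. We apply Lemma \ref{vanishing} to each coefficient, with $\eta=(s_{m+1}/s_m)^{m-1}$. So this part equals $u_a-u_b$, where $u_a$ is homogeneous of degree $m$ and has coefficients of norm $\leq s_{m+1}^{m-1}$. Then $h_a^{(m)}=x+u_a$ lies in $G_m(s_{m+1})(V_a)$, and
\[
g_{ab}^{(m+1)}=(h_a^{(m)})^{-1}\circ g^{(m)}_{ab}\circ h_b^{(m)}
\]
is a cocycle with values in $G_{m+1}(s_{m+1})$.

All composites $h_a^{(2)}\circ\cdots\circ h_a^{(m)}$ lie in the single group $G_2(s_{\infty})(V_a)$, and each of their coefficients is eventually independent of $m$. So they have a limit $h_a\in G_2(s_{\infty})(V_a)$. By construction $g_{ab}=h_a\circ h_b^{-1}$, as desired.
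\end{proof}

\subsection{Neighbourhoods of sections}
\begin{cor}\label{suspension}
Let $Z\to Y$ be a smooth morphism of rigid spaces of relative dimension $n$ with a section $\sigma$. Assume $\sigma^*T_{Z/Y}$ is trivial on $\tY$. Then there are a continuous action of $\pi$ on $\bB^n$ fixing $0$ and a $\pi$-equivariant open immersion
\[
\Psi:\tY\times\bB^n\longrightarrow\tY\times_YZ
\]
over $\tY$, which restricts to $\sigma$ on $\tY\times\{0\}$. In particular, $(\tY\times\bB^n)/\pi$ is an open neighbourhood of $\sigma(Y)$ in $Z$.
\end{cor}
\begin{proof}
Cover $Y$ by finitely many affinoids $U_a$ such that the ideal of $\sigma$ has $n$ generators near $\sigma(U_a)$. These generators define a map to $U_a\times\mathbb A^n$ which is \'etale along $\sigma(U_a)$ and identifies it with the zero section. So it is an isomorphism on tubular neighbourhoods (cf. \cite[Theorem 1.18]{Kie}). We get open immersions $e_a:U_a\times\bB^n(r)\to Z$ over $Y$. The germs $g_{ab}=e_a^{-1}\circ e_b$ lie in $\calG_n(U_a\cap U_b)$. They define a nonlinear generalised representation with linear part $\sigma^*T_{Z/Y}\otimes\hO$.

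By Theorem \ref{nonlinear}, there are $h_a\in\calG_n(\tY\times_YU_a)$ with $g_{ab}=h_a\circ h_b^{-1}$. For small $r'$, the maps $e_a\circ h_a$ glue to an open immersion $\Psi:\tY\times\bB^n(r')\to\tY\times_YZ$. The two pull-backs of $\Psi$ to $\tY\times\pi$ differ by the associated nonlinear representation. After a linear change of coordinates and a further shrinking, this representation acts on $\bB^n(r')$ by Remark \ref{action on disc}, and $\Psi$ is equivariant. Finally, we rescale the coordinates.
\end{proof}

\section{A restriction theorem for polystable bundles}\label{Sec 3}
We work over $\bC$ in this section, except in the last corollary. Our goal is the following theorem.

\begin{thm}\label{solvable curves}
Let $S$ be a smooth complex projective variety of dimension $d\geq1$ with an ample divisor $H$. Assume that every finite dimensional unitary representation of $\pi_1(S(\bC))$ has virtually abelian image. Let $E$ be an $H$-polystable vector bundle of slope zero. Then every finite subset of $S$ lies on a non-constant curve $f:D\to S$ such that $f^*E$ is solvable.
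\end{thm}

\subsection{The flag bundle}
Fix a K\"ahler form $\omega\in c_1(H)$. By the Donaldson--Uhlenbeck--Yau theorem \cite{UY}, $E$ has a Hermitian metric whose Chern curvature $F$ satisfies
\begin{equation}\label{HE}
F\wedge\omega^{d-1}=0.
\end{equation}
Let $\Hol$ be the holonomy group and let $K$ be its closure in the unitary group. We replace $S$ by the finite \'etale cover defined by $\pi_1(S)\to\pi_0(K)$, and we pull back $E$, its metric and $\omega$. It is enough to prove the conclusion of the theorem on this cover. The assumption on $\pi_1(S)$ is preserved, as one sees by inducing representations. So $K$ is connected from now on.

Let $P\to S$ be the holonomy reduction to $K$, with connection form $\theta$. Let $T\subset K$ be a maximal torus, let $G$ be the complexification of $K$, and let $B\supset T$ be a Borel subgroup. Since $F$ has type $(1,1)$, the bundle $P\times^KG$ is holomorphic. Put
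\[
W=P/T=(P\times^KG)/B.
\]
The connection gives a smooth splitting $TW=\calH\oplus\calV$ into horizontal and vertical complex subbundles. Each character $\lambda$ of $T$ defines a holomorphic line bundle $L_{\lambda}$ on $W$. For a suitable regular character $\lambda_0$, the bundle $L_{\lambda_0}$ is ample on the fibres, so $W$ is projective. The pull-back of $E$ to $W$ has a filtration whose graded pieces are among the $L_{\lambda}$. Let
\[
\Lambda\subset N^1(W)_{\bR}
\]
be the span of the classes $c_1(L_{\lambda})$.

\begin{lem}\label{transitive}
Any two points of $W$ are joined by a piecewise smooth horizontal path.
\end{lem}
\begin{proof}
We have to show that $\Hol$ is transitive on $K/T$. The restricted holonomy group $\Hol^0$ is a connected Lie subgroup of $K$ which is normal in $\Hol$. So its Lie algebra $\frakh$ is an ideal of $\frakk=\mathrm{Lie}(K)$. Suppose that a simple ideal $\frakk_1$ is not contained in $\frakh$. Then $\Hol^0$ acts trivially on $\frakk_1$. As $\Hol/\Hol^0$ is a quotient of $\pi_1(S)$, we get a homomorphism with dense image from $\pi_1(S)$ to the compact adjoint group of $\frakk_1$. This contradicts our assumption. Therefore $\Hol^0$ contains the derived group of $K$, which is transitive on $K/T$.
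\end{proof}

\begin{prop}\label{no psef}
The only pseudo-effective class in $\Lambda$ is zero.
\end{prop}
\begin{proof}
Regard a real weight $\lambda$ as a linear form on $\frakk$ by orthogonal projection to $\mathrm{Lie}(T)$. With a suitable normalisation, the corresponding class in $\Lambda$ is represented by
\[
\omega_{\lambda}=d\langle\lambda,\theta\rangle=\langle\lambda,F\rangle-\tfrac12\langle\lambda,[\theta,\theta]\rangle=\omega_{\lambda}^h+\omega_{\lambda}^v.
\]
Here $\omega^h_{\lambda}=\langle\lambda,F\rangle$ is purely horizontal and $\omega_{\lambda}^v$ is purely vertical. By (\ref{HE}), we have $\omega^h_{\lambda}\wedge\omega^{d-1}=0$. Let $m$ be the complex dimension of $K/T$ and put
\[
\Omega=\omega_{\lambda_0}^m\wedge\omega^{d-1}=(\omega_{\lambda_0}^v)^m\wedge\omega^{d-1}.
\]
The first expression shows that $\Omega$ is closed. The second shows that $\omega_{\lambda}\wedge\Omega=0$ for all $\lambda$.

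Let $\Theta$ be a closed positive $(1,1)$-current whose class lies in $\Lambda$. Then $\int_W\Theta\wedge\Omega=0$. In a smooth local unitary frame adapted to $\calH\oplus\calV$, the coefficients of $\Theta$ form a positive semidefinite matrix of measures. As $\omega^v_{\lambda_0}$ is positive on $\calV$, the measure $\Theta\wedge\Omega$ is a positive multiple of the sum of the horizontal diagonal entries. So these entries vanish, and by positivity so do the corresponding rows and columns. In other words, every horizontal vector field belongs to the $C^{\infty}(W)$-module
\[
\calN=\{\text{smooth real vector fields }v\text{ on }W\text{ with }\iota_v\Theta=0\}.
\]

Since $d\Theta=0$, Cartan's formula shows that the Lie derivative of $\Theta$ along any $v\in\calN$ vanishes. Hence $\calN$ is closed under brackets, and the flow of a time-dependent vector field in $\calN$ preserves $\Theta$ and $\calN$. Every smooth path in $S$ is a trajectory of a time-dependent vector field, which we can lift horizontally. So by Lemma \ref{transitive}, the subspaces $\calN_w=\{v(w):v\in\calN\}$ of $T_wW$ have constant dimension. They form an involutive distribution containing $\calH$. Applying Lemma \ref{transitive} again, we see that the resulting foliation has only one leaf. A leaf of positive codimension has measure zero, so $\calN_w=T_wW$ for all $w$. Therefore $\Theta=0$.
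\end{proof}

\begin{proof}[Proof of Theorem \ref{solvable curves}]
If $\dim W=1$, then $W=S$ and $\Lambda=0$ by Proposition \ref{no psef}, so we may take $D=S$. Assume $n=\dim W\geq 2$. By Proposition \ref{no psef} and Lemma \ref{orthogonal}, there are a birational morphism $\mu:W'\to W$ from a smooth projective variety and ample divisors $A_1,A_2$ on $W'$ with $A_1^{n-2}\cdot A_2\cdot\mu^*L_{\lambda}=0$ for all $\lambda$.

Enlarge the given finite set so that it has at least two points, and lift it to $W'$. By Bertini's theorem, the lifted points lie on a smooth connected complete intersection curve $D$ whose class is a multiple of $A_1^{n-2}\cdot A_2$. The map $f:D\to S$ is non-constant, and each $L_{\lambda}$ has degree zero on $D$. So $f^*E$ is solvable.
\end{proof}

\subsection{Varieties with numerically trivial canonical divisor}
The next lemma is a standard consequence of results of Greb--Kebekus--Peternell and Campana.

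\begin{lem}\label{virtually abelian}
Let $X$ be a terminal complex projective variety with $K_X\equiv 0$. Every finite dimensional complex representation of $\pi_1(X^{\reg})$ has virtually abelian image.
\end{lem}
\begin{proof}
By \cite[Theorem 1.5]{GKP}, there is a finite cover $X'\to X$, \'etale over $X^{\reg}$, such that the surjection $\pi_1(X'^{\reg})\to\pi_1(X')$ is an isomorphism on profinite completions. The group $\pi_1(X'^{\reg})$ has finite index in $\pi_1(X^{\reg})$. Finitely generated linear groups are residually finite, so every linear representation of $\pi_1(X'^{\reg})$ factors through $\pi_1(X')$. The latter is a quotient of $\pi_1(X'')$ for a resolution $X''\to X'$. Since $X'$ is terminal and $K_{X'}\equiv0$, the divisor $K_{X'}$ is torsion \cite{Kaw}, and so $\kappa(X'')=0$. Such a variety is special in the sense of Campana, and linear quotients of its fundamental group are virtually abelian \cite[Theorems 5.1 and 7.8]{Cam}.
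\end{proof}

\begin{cor}\label{curves on CY}
Let $X$ be a terminal projective variety over $\Cp$ of positive dimension with $K_X\equiv 0$, and let $k\geq 1$. Then any $k$ general points of $X$ lie on a non-constant curve $f:D\to X^{\reg}$ of genus at least two such that $f^*T_X$ is solvable. If $X$ is smooth, the points may be arbitrary.
\end{cor}
\begin{proof}
The statement is algebraic, so we may identify $\Cp$ with $\bC$. The condition on the genus is achieved by replacing $D$ with a finite cover. Fix an ample divisor $H$. By \cite[Theorem A]{Gue}, the tangent sheaf is a direct sum of $H$-stable sheaves of slope zero. If $X$ is smooth, we conclude by Lemma \ref{virtually abelian} and Theorem \ref{solvable curves}.

In general, the singular locus has codimension at least three. So we may assume $\dim X\geq3$, and a general complete intersection surface $S$ of large multiples of $H$ is smooth and lies in $X^{\reg}$. The stable summands of $T_X$ remain stable on $S$ by the restriction theorem of Mehta--Ramanathan; one may apply \cite[Theorem 5.2]{Lan} on a resolution of $X$. The Lefschetz theorem for quasi-projective varieties \cite[Part II, 1.2]{GM} gives $\pi_1(S)\cong\pi_1(X^{\reg})$. So Theorem \ref{solvable curves} applies to $T_X|_S$. Finally, if the degrees are large, the incidence variety of complete intersections with $k$ distinct marked points is irreducible and dominates $X^k$. Hence $k$ general points lie on such a surface $S$.
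\end{proof}

\section{Families of perfectoid curves}\label{Sec 4}
We return to $\Cp$. Let $D$ be a curve of positive genus. By \cite[\S5]{BGH}, $\tD$ is represented by a perfectoid space. Its structure sheaf is given by $\hO$. The product $\tD\times\bB^n$ is an adic space, locally the spectrum of a Tate algebra over a perfectoid ring. For $Y=D$, the power series in the proof of Corollary \ref{suspension} define $\Psi$ as a morphism of adic spaces.

\begin{dfn}\label{Dfn-family}
Let $X$ be a smooth rigid space of pure dimension $d$. A {\bf family of perfectoid curves} in $X$ is a morphism of adic spaces $\Phi:\tD\times\bB^n\to X$ over $\Cp$. For $y\in\tD(\Cp)$, let $\Phi_y:\bB^n\to X$ be its restriction.
\begin{enumerate}
\item The family {\bf sweeps out} $X$ if the $\Phi_y$ are not all equal, and some $\Phi_y$ is smooth at some point of $\bB^n(\Cp)$.
\item The family {\bf bends} if there are $y,y'\in\tD(\Cp)$ and $b\in\bB^n(\Cp)$ such that $\Phi_y$ is smooth at $b$ and $(\Phi_y,\Phi_{y'}):\bB^n\to X\times X$ has rank $>d$ at $b$.
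\item A map $\tD\to X$ is a {\bf free perfectoid curve} if it is non-constant on $\tD(\Cp)$ and equals $\Phi(-,0)$ for a family in which every $\Phi_y$ is smooth at $0$.
\end{enumerate}
\end{dfn}

\begin{prop}\label{existence}
Let $f:D\to X$ be a non-constant map such that $f^*T_X$ is solvable. Then there are a continuous action of $\pi_1(D)$ on $\bB^d$ and a $\pi_1(D)$-invariant family $\Phi:\tD\times\bB^d\to X$ such that $\Phi(-,0)$ is the composite $\tD\to D\to X$ and
\[
(\pr,\Phi):\tD\times\bB^d\longrightarrow\tD\times X
\]
is an open immersion. In particular, this composite is free and $\Phi$ sweeps out $X$.
\end{prop}
\begin{proof}
The graph of $f$ is a section of $D\times X\to D$ with normal bundle $f^*T_X$. This bundle is trivial on $\tD$ by Lemma \ref{solvable is trivial}. Now apply Corollary \ref{suspension}.
\end{proof}

All the restrictions on families come from the following observation.

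\begin{prop}\label{tensors}
Let $\Phi:\tD\times\bB^n\to X$ be a family. Every function on $\tD\times\bB^n$ is pulled back from $\bB^n$. For any $s\in\rH^0(X,K_X^{\otimes m})$, the section $\Phi_y^*s$ of $(\Omega^d_{\bB^n})^{\otimes m}$ is independent of $y$.
\end{prop}
\begin{proof}
A function on $\tD\times\bB^n$ has a unique expansion $\sum a_Ix^I$ with $a_I\in\calO(\tD)$, and $\calO(\tD)=\Cp$ by Lemma \ref{vanishing}. This proves the first assertion. The derivations $\partial/\partial x_i$ define a map $\Phi^*\Omega^1_X\to\bigoplus_i\calO\,dx_i$, whose restriction to the fibre over $y$ is the differential of $\Phi_y$. The coefficients of the image of $s$ are functions on $\tD\times\bB^n$, so the second assertion follows from the first.
\end{proof}

As for free rational curves, one can move a family off any subset of codimension two. The curves in the family need not be algebraic, so we count residual transcendence degrees instead of dimensions.

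\begin{lem}\label{avoid}
Let $X$ be a smooth variety of dimension $d$, and let $Z\subset X$ be a closed subset of codimension at least two. Let $\Phi$ be as in Proposition \ref{existence}. Then there is a polydisc $\bB'\subset\bB^d$ of dimension $d$ such that $\Phi(\tD\times\bB')$ does not meet $Z$. The restricted family sweeps out $X\setminus Z$.
\end{lem}
\begin{proof}
We work with the Berkovich spaces of rank one points. For a complete extension $L$ of $\Cp$, let $\tau(L)$ be the transcendence degree of its residue field over $\overline{\bF}_p$. We denote by $\calH(w)$ the completed residue field at a point $w$.

The set $\Phi^{-1}(Z)$ is compact, so its image $Q$ in $\bB^d$ is closed. Let $w\in\Phi^{-1}(Z)$ lie over $y\in\tD$. The field $\calH(y)$ is the completion of an algebraic extension of the completed residue field at a point of $D$. So $\tau(\calH(y))\leq 1$. As $(\pr,\Phi)$ is an open immersion, $\calH(w)$ is the completed residue field at a point of $Z_{\calH(y)}$. Hence
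\[
\tau(\calH(w))\leq\tau(\calH(y))+\dim Z\leq d-1.
\]
The Gauss point of $\bB^d$ has $\tau=d$, so it does not lie in $Q$. Thus the complement of $Q$ is open and non-empty. It contains a $\Cp$-point and a polydisc $\bB'$ around it.

The maps $\Phi_y$ are still smooth on $\bB'$. Two of them which differ on $\bB^d$ also differ on $\bB'$, by the identity theorem.
\end{proof}

\section{Perfectoid curves and the Kodaira dimension}\label{Sec 5}
\subsection{Statement}
\begin{thm}\label{main}
Let $X$ be a smooth projective variety over $\Cp$ of dimension $d\geq1$.
\begin{enumerate}
\item If $\kappa(X)=d$, then no family of perfectoid curves sweeps out $X$.
\item If $\kappa(X)<d$ and $X$ has a good minimal model, then some family sweeps out $X$.
\item If $X$ is uniruled, then some family sweeps out $X$ and bends. If $\kappa(X)\geq0$, then no family bends.
\item Let $X_0$ be a terminal projective variety with $K_{X_0}$ semiample and with Iitaka fibration $\varphi$. If $g:\tD\to X_0^{\reg}$ is free, then $g(\tD(\Cp))$ lies in a fibre of $\varphi$. If $\varphi$ is not birational, then for every $k$, any $k$ general points of a general fibre lie on such a curve.
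\item If $K_X\equiv 0$, then every finite subset of $X(\Cp)$ lies on a non-constant curve $f:D\to X$ whose graph has an open neighbourhood isomorphic over $D$ to $(\tD\times\bB^d)/\pi_1(D)$, for a continuous action of $\pi_1(D)$ on $\bB^d$.
\end{enumerate}
\end{thm}

\begin{rmk}
By \cite{Lai}, a variety with $\kappa\geq0$ has a good minimal model if the general fibre of its Iitaka fibration has one. So (2) applies in particular whenever $\max(0,d-3)\leq\kappa(X)<d$.
\end{rmk}

\subsection{Proof of Theorem \ref{main}}
We prove (5) and (4) first.

\smallskip
(5) Combine Corollary \ref{curves on CY} with Proposition \ref{existence}.

\smallskip
(4) Choose $m$ such that $mK_{X_0}$ is Cartier and base point free and defines $\varphi$. Let $s_0,\dots,s_N$ be a basis of its sections. Let $g=\Phi(-,0)$ be free. Fix $y\in\tD(\Cp)$ and a basis of the fibre of $K^{\otimes m}$ at $g(y)$. Then
\[
(\Phi_y^*s_i)(0)=s_i(g(y))\cdot v_y,
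\]
where $v_y$ does not depend on $i$. It is non-zero because $\Phi_y$ is smooth at $0$. So the left hand sides determine the point $\varphi(g(y))$. They are independent of $y$ by Proposition \ref{tensors}. This proves the first assertion.

A general fibre $X_1$ of $\varphi$ is a terminal projective variety with $K_{X_1}\equiv0$. Moreover, $X_1^{\reg}=X_1\cap X_0^{\reg}$, and $\varphi$ is smooth along this set. If $\varphi$ is not birational, then $\dim X_1>0$. Corollary \ref{curves on CY} gives a curve $f:D\to X_1^{\reg}$ through $k$ general points such that $f^*T_{X_1}$ is solvable. The exact sequence
\[
0\to f^*T_{X_1}\to f^*T_{X_0}\to\calO_D^{\,\dim X_0-\dim X_1}\to 0
\]
shows that $f^*T_{X_0}$ is solvable. We conclude by Proposition \ref{existence}.

\smallskip
(2) Let $X_0$ be a good minimal model of $X$. Its Iitaka fibration is not birational. So the proof of (4) gives a family in $X_0^{\reg}$ as in Proposition \ref{existence}. The map $X_0\dashrightarrow X$ contracts no divisor, so it is an open immersion on $X_0^{\reg}\setminus Z$ for a closed subset $Z$ of codimension at least two. By Lemma \ref{avoid}, a subfamily sweeps out $X_0^{\reg}\setminus Z$, and hence $X$.

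\smallskip
(1) Choose $m$ such that the pluricanonical map $\varphi_m=[s_0:\cdots:s_N]$ is birational onto its image. Let $U\subset X$ be the complement of the base locus. There is a non-empty Zariski open subset $U'\subset U$ such that each point of $U'$ is the only point in its fibre of $\varphi_m|_U$.

Let $\Phi$ be a family such that $\Phi_y$ is smooth somewhere. Consider the points $b\in\bB^n(\Cp)$ at which $\Phi_y$ is smooth and $\Phi_y(b)\in U'$. They form a non-empty open set. For such a $b$ and any $y'$, Proposition \ref{tensors} gives
\[
(\Phi_{y'}^*s_i)(b)=(\Phi_y^*s_i)(b)\qquad(0\leq i\leq N),
\]
and these tensors do not all vanish. So $\Phi_{y'}(b)\in U$ and $\varphi_m(\Phi_{y'}(b))=\varphi_m(\Phi_y(b))$. By the choice of $U'$, we get $\Phi_{y'}(b)=\Phi_y(b)$. The identity theorem now shows that $\Phi_{y'}=\Phi_y$ for all $y'$. Thus $\Phi$ does not sweep out $X$.

\smallskip
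(3) If $X$ is uniruled, it contains a free rational curve $g:\bP^1\to X$. The scheme $\mathrm{Hom}(\bP^1,X)$ and its evaluation maps are smooth at $g$ \cite[II.3]{Kol}. Choose a polydisc neighbourhood $\bB^n$ of $g$ and a finite map $D\to\bP^1$ from a curve of positive genus. We get a family $\Phi:\tD\times\bB^n\to X$ which sweeps out $X$. Take $y,y'$ with distinct images $t,t'\in\bP^1$ such that $dg(t')\neq0$. A vector field on $\bP^1$ which vanishes at $t$ but not at $t'$ gives a tangent vector at $g$ which is killed by $d\Phi_y$ but not by $d\Phi_{y'}$. So $\Phi$ bends.

Now let $s\neq0$ be a pluricanonical form on $X$, and suppose that a family bends at $(y,y',b)$. The conditions on $b$ are open, so we may assume $s(\Phi_y(b))\neq0$. Then $(\Phi_y^*s)(b)$ is a power of a non-zero decomposable $d$-form, whose kernel is $\ker d\Phi_y(b)$. It equals $(\Phi_{y'}^*s)(b)$ by Proposition \ref{tensors}. Hence $\ker d\Phi_{y'}(b)=\ker d\Phi_y(b)$, and $(\Phi_y,\Phi_{y'})$ has rank $d$ at $b$. This contradiction completes the proof. \qed

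\begin{cor}\label{deformation}
Let $q:\calX\to T$ be a smooth morphism of smooth rigid spaces, and let $t_0\in T(\Cp)$. Assume that $\calX_{t_0}$ is a projective variety of dimension $d\geq 1$ with numerically trivial canonical bundle. Then there are a curve $D$, an open neighbourhood $T'$ of $t_0$ and an open immersion
\[
\tD\times\bB^d\times T'\longrightarrow\tD\times\calX
\]
over $\tD\times T$, whose fibre over each $t\in T'(\Cp)$ is a family sweeping out $\calX_t$.
\end{cor}
\begin{proof}
We may assume that $T$ is a polydisc, of dimension $e$ say, and that $\calX$ is connected. Choose $f:D\to\calX_{t_0}$ by Corollary \ref{curves on CY}. Then $f^*T_{\calX}$ is an extension of $\calO_D^e$ by a solvable bundle, so it is solvable. Proposition \ref{existence} gives a family $\Phi:\tD\times\bB^{d+e}\to\calX$. By Proposition \ref{tensors}, $q\circ\Phi$ factors through a map $\bB^{d+e}\to T$, which is smooth at $0$. By the implicit function theorem, this map is a projection $\bB^d\times T'\to T'$ near $0$. This gives the open immersion. Finally, choose $y,y'$ with $\Phi_y(0,t_0)\neq\Phi_{y'}(0,t_0)$. After shrinking $T'$, we have $\Phi_y(0,t)\neq\Phi_{y'}(0,t)$ for all $t\in T'(\Cp)$.
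\end{proof}

\section{Appendix}
We prove the lemma used in Section \ref{Sec 3}. In its situation, the duality theorem of \cite{BDPP} gives a sum of moving curves which is orthogonal to $\Lambda$. We need a single irreducible curve.

Let $W$ be a smooth complex projective variety of dimension $n\geq 2$. The volume is a continuous function on $N^1(W)_{\bR}$ which is positive exactly on the big cone. It is invariant under birational pull-back and does not decrease when a pseudo-effective class is added. We also use the following facts; see \cite[\S\S2.2 and 11.4]{Laz} for the first three and \cite[Theorem A]{BFJ} for the last.
\begin{enumerate}
\item[(a)] The function $\vol^{1/n}$ is concave on the big cone.
\item[(b)] If $A$ and $A'$ are nef, then $\vol(A-A')\geq A^n-nA^{n-1}\cdot A'$.
\item[(c)] For a big class $\alpha$ and $\epsilon>0$, there are a birational morphism $\mu:W'\to W$ from a smooth projective variety and an ample class $A$ on $W'$ such that $\mu^*\alpha-A$ is pseudo-effective and $A^n>\vol(\alpha)-\epsilon$.
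\item[(d)] The function $\vol$ is of class $C^1$ on the big cone.
\end{enumerate}

\begin{lem}\label{orthogonal}
Let $\Lambda\subset N^1(W)_{\bR}$ be a subspace defined over $\bQ$ which contains no non-zero pseudo-effective class. Then there are a birational morphism $\mu:W'\to W$ from a smooth projective variety and ample divisors $A_1,A_2$ on $W'$ such that
\[
A_1^{n-2}\cdot A_2\cdot\mu^*\lambda=0\quad\text{for all }\lambda\in\Lambda.
\]
\end{lem}
\begin{proof}
We may assume $\Lambda\neq0$. Fix an ample class $h$. The pseudo-effective classes in $h+\Lambda$ form a closed convex set which contains no half-line, so it is compact. Let $\alpha_0$ be a point where $\vol$ attains its maximum $v_0>0$ on this set. Put
\[
Q=\{\alpha\in h+\Lambda:\vol(\alpha)\geq v_0/2\}.
\]
By (a), $Q$ is a compact convex neighbourhood of $\alpha_0$ in $h+\Lambda$, and
\begin{equation}\label{inward}
d\vol_{\alpha}(\alpha_0-\alpha)>0\quad\text{for all }\alpha\in\partial Q.
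\end{equation}

We first make (c) continuous in $\alpha$. Fix $\epsilon>0$. For $\alpha\in Q$, take $\mu$ and $A$ as in (c). For small $\tau>0$ and for all $\alpha'$ close enough to $\alpha$, the class
\[
\mu^*\alpha'-(1-\tau)A=(1-\tau)(\mu^*\alpha-A)+\mu^*(\tau\alpha+\alpha'-\alpha)
\]
is pseudo-effective, and $((1-\tau)A)^n>\vol(\alpha')-\epsilon$. So one class works on a neighbourhood of $\alpha$. Cover $Q$ by finitely many such neighbourhoods and pull the classes back to a common smooth model $\mu:W'\to W$. They become nef and big. We can make them ample again by subtracting arbitrarily small effective classes. Now glue them by a partition of unity. Using (a), we obtain a continuous family of ample classes $A(\alpha)$ on $W'$ such that, for all $\alpha\in Q$,
\begin{equation}\label{approximation}
\mu^*\alpha-A(\alpha)\text{ is pseudo-effective}\quad\text{and}\quad A(\alpha)^n>\vol(\alpha)-\epsilon.
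\end{equation}

Let $\gamma$ run through a fixed basis of $N^1(W)_{\bR}$ consisting of ample classes, and let $t>0$. By (\ref{approximation}), the binomial formula and (b), we have
\[
\vol(\alpha\pm t\gamma)\geq A(\alpha)^n\pm nt\,A(\alpha)^{n-1}\cdot\mu^*\gamma.
\]
Therefore
\[
\frac{\vol(\alpha)-\vol(\alpha-t\gamma)-\epsilon}{t}\leq n\,A(\alpha)^{n-1}\cdot\mu^*\gamma\leq\frac{\vol(\alpha+t\gamma)-\vol(\alpha)+\epsilon}{t}.
\]
Choose $t$ small, and then $\epsilon$ much smaller than $t$. By (d), the linear form $n\,A(\alpha)^{n-1}\cdot\mu^*(-)$ is then as close as we like to $d\vol_{\alpha}$, uniformly on $Q$. Let $u(\alpha)\in\Lambda^*$ be its restriction to $\Lambda$. By (\ref{inward}), we may assume that $u(\alpha)(\alpha_0-\alpha)>0$ on $\partial Q$.

Identify $\Lambda^*$ with $\Lambda$ by an inner product. On $\partial Q$, the map $u$ is linearly homotopic to $\alpha\mapsto\alpha_0-\alpha$ through nowhere vanishing maps. So it does not extend to a nowhere vanishing map on $Q$, and $u$ must have a zero. This gives an ample real class $A$ on $W'$ with $A^{n-1}\cdot\mu^*\Lambda=0$.

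It remains to pass to rational classes. For a class $A'$ on $W'$, consider
\[
T_{A'}:N^1(W')_{\bR}\to\Lambda^*,\qquad\beta\mapsto\big(\lambda\mapsto A'^{\,n-2}\cdot\beta\cdot\mu^*\lambda\big).
\]
By the Hodge index theorem, the pairing defined by $A^{n-2}$ on $N^1(W')_{\bR}$ is non-degenerate. So $T_A$ is surjective, and $\ker T_{A'}$ varies continuously for $A'$ near $A$. Since $A\in\ker T_A$, we can choose a rational ample class $A_1$ near $A$ such that $\ker T_{A_1}$ meets the ample cone. This kernel is defined over $\bQ$, so it contains a rational ample class $A_2$. We conclude by clearing denominators.
\end{proof}

\end{document}
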